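# Global rigidity of wonderful symmetric varieties and of the Cayley Grassmannian

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over $\mathbb C$. A manifold $X$ is *rigid under projective deformation* if, in every smooth projective family over a connected base with one fibre isomorphic to $X$, all fibres are isomorphic to $X$. It is *rigid under Fano deformation* if this holds for families of Fano manifolds. For Fano manifolds of Picard number one the two notions agree.

The following results were known.

* Rational homogeneous spaces of Picard number one are rigid (Hwang–Mok [HM2]), except for $B_3/P_2$ (Pasquier–Perrin [PP]).
* There are six non-homogeneous smooth projective symmetric varieties of Picard number one (Ruzzi [R]). Four are rigid by Chen–Fu–Li [CFL], and the double Cayley Grassmannian is rigid by Kim–Park [KP]. For the sixth, the Cayley Grassmannian, only local rigidity was known [M2].
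* Fano wonderful varieties are locally rigid (Bien–Brion [BB]). Answering a question of Bien and Brion, Fu and Li [FL] proved that wonderful compactifications of *groups* are rigid under Fano deformation.

We settle the problem for both classes of symmetric varieties.

**Theorem A.** *Let $G$ be a semisimple adjoint group with an involution $\theta$, and let $X$ be the wonderful compactification of $G/G^\theta$. If $X$ is Fano, then it is rigid under Fano deformation.*

**Theorem B.** *The Cayley Grassmannian is rigid under projective deformation. Consequently, so is every smooth projective symmetric variety of Picard number one.*

The second sentence follows from the first and the results above. Note that $B_3/P_2$ is not a symmetric variety: it has an invariant contact structure, whereas invariant distributions on symmetric spaces are integrable.

Fu and Li expected wonderful group compactifications to be rigid even under projective deformation [FL, Introduction]. This is false, so Theorem A cannot be extended in that direction.

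**Proposition C.** *The wonderful compactification of $\mathrm{PGL}_3$ is not rigid under projective deformation.*

*Proof.* This variety is the blow-up of $\mathbb P(M_3)$ along the rank one locus $\mathbb P^2\times\mathbb P^2$, and its automorphism group has dimension $16$. The map $m\mapsto m-\frac{1-t}{3}\operatorname{tr}(m)I$ is invertible for $t\ne0$. For $t=0$ it still embeds $\mathbb P^2\times\mathbb P^2$, because $I$ is not on the secant variety. Blowing up the images gives a smooth projective family. At $t=0$ the centre lies in a hyperplane. Translations, homotheties and conjugations therefore give a group of dimension $17$ acting on the central fibre. ∎

**Method.** The earlier proofs identify the variety of minimal rational tangents (VMRT) of the central fibre and then bound its automorphism group. For general symmetric spaces the VMRT can be reducible or non-rigid, and the usual tangent-line criterion does not show that its limit spans the tangent space. We prove instead that the canonical connection of the symmetric space has no pole along the central fibre (Theorem 4.1). Normal coordinates then describe the whole family, and fixed loci of finite groups show that it is trivial.

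The use of minimal rational curves is due to Hwang and Mok. Their interpretation as geodesics appears in Hwang–Li [HL]. Toric fixed loci were introduced in [FL], and the involution $\theta$ was used in [CFL].

## 2. Preliminaries

### 2.1 Results used

* **(F1)** A rational homogeneous space of Picard number one other than $B_3/P_2$ is rigid under projective deformation [HM2].
* **(F2)** A product of Fano manifolds that are rigid under Fano deformation is rigid under Fano deformation [Li].
* **(F3)** In a smooth family of Fano manifolds over a curve, the nef cone is locally constant [W1]. Sections of any line bundle on a fibre extend to nearby fibres [dFH, Theorem 1.1].
* **(F4)** Consider a covering family of rational curves on a projective variety whose members through a general point $x$ form a proper family. These members are immersed at $x$, and the tangent map is finite [Ke, Theorems 3.3 and 3.4]. If the variety is smooth, the tangent map is birational onto its image [HM1].
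* **(F5)** The varieties in Theorem A and the Cayley Grassmannian are locally rigid [BB, Proposition 4.2], [M2].

### 2.2 Reductions and notation

The wonderful compactification of a product is the product of the wonderful compactifications. The group case is [FL]. In rank one, $X$ is $\mathbb P^n$, $\mathbb P^n\times\mathbb P^n$, $\mathrm{Gr}(2,2n)$ or $E_6/P_1$. By (F1) and (F2) we may therefore assume that $G$ is simple and that the symmetric space has rank $r\ge2$.

From now on, $X$ is either such a Fano wonderful variety or the Cayley Grassmannian $CG\supset G_2/\mathrm{SO}_4$. Let $o$ be the base point and $H=(G^\theta)^0$. Write $\mathfrak g=\mathfrak h\oplus\mathfrak p$ with $\mathfrak p=T_oX$, and let $\kappa$ be the Killing form. The group $\Gamma=\operatorname{Aut}(G,\theta)$ acts on $X$ and fixes $o$.

By (F5), it suffices to treat a Fano manifold $X_0$ in the closure of the orbit of $X$ in a pluri-anticanonical Hilbert scheme. Choosing a curve in this closure and passing to a finite cover, we obtain an algebraic family of Fano manifolds with central fibre $X_0$, trivialized away from $X_0$. We restrict it to a small disc:
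$$\pi:\mathcal X\to\Delta,\qquad \mathcal X|_{\Delta^*}=X\times\Delta^*.$$
We must prove that $X_0\cong X$.

Put $R=\mathbb C\{t\}$ and $F=R[1/t]$. We freely shrink $\Delta$, make finite base changes, and change the trivialization by elements of $G(F)$. All projective bundles parametrize lines.

Let $\mathcal D\subset\mathcal X$ be the closure of the boundary $X\setminus G\cdot o$ of the fibres over $\Delta^*$. Choose a general point $x\in X_0\setminus\mathcal D$ and a section $\sigma$ through it. We arrange that $\sigma(t)=o$ for $t\neq0$. Then
$$\mathcal T=\sigma^*T_{\mathcal X/\Delta}$$
is an $R$-lattice in $\mathfrak p\otimes F$.

**Lemma 2.1** (Matsusaka–Mumford). *Consider two smooth polarized families over $\Delta$ with connected fibres, and a meromorphic map between them that is a polarized isomorphism over $\Delta^*$. If it is a local biholomorphism at one point of the central fibre, then it is an isomorphism.*

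*Proof.* The map is an isomorphism in codimension one, so it identifies the section algebras of the polarizations. ∎

### 2.3 Minimal curves

Let $\delta$ be the least anticanonical degree of a rational curve through $o$. Call a free rational curve of degree $\delta$ in a fibre of $\pi$ *minimal*. For wonderful $X$, the minimal curves through $o$ were determined by Brion, Kim and Perrin [BKP].

**Restricted root system of type $A_r$.** Here $X$ is obtained by blow-ups from $\mathbb P(J)$, where $J$ is a simple Jordan algebra. The minimal curves are the strict transforms of the lines joining $o$ to the rank one locus $Z$. This locus is $\mathbb P^r$, $\mathrm{Gr}(2,2r+2)$ or $E_6/P_1$, and $\operatorname{Aut}Z=G$.

**All other types.** Let $\mathcal C\subset\mathbb P(\mathfrak p)$ be the union of the closed $H$-orbits. The minimal curves are the closures of $\exp(\mathbb Ce)\,o$ for $[e]\in\mathcal C$. In the Hermitian cases, $\mathfrak p=\mathfrak p_+\oplus\mathfrak p_-$ and $\mathcal C=\mathcal C_+\sqcup\mathcal C_-$.

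| Type | $\mathcal C$, or each of $\mathcal C_\pm$ |
|---|---|
| Hermitian | $\mathbb P^{p-1}\times\mathbb P^{q-1}$, $Q^{q-2}$, $v_2(\mathbb P^{r-1})$, $\mathrm{Gr}(2,n)$, $D_5/P_5$, $E_6/P_1$ |
| BDI$(p,q)$, $3\le p\le q$, $q\ge4$ | $Q^{p-2}\times Q^{q-2}$ |
| CII$(p,q)$, $2\le p\le q$ | $\mathbb P^{2p-1}\times\mathbb P^{2q-1}$ |
| EI, EV, EVIII | $\mathrm{LG}(4,8)$, $\mathrm{Gr}(4,8)$, $D_8/P_8$ |
| FI, EII, EVI, EIX | $\mathbb P^1\times S$ with $S=\mathrm{LG}(3,6)$, $\mathrm{Gr}(3,6)$, $D_6/P_6$, $E_7/P_7$ |

The wonderful compactification of $G_2/\mathrm{SO}_4$ is not Fano and is omitted. Every product in the table is polarized by $\mathcal O(1,\dots,1)$, except in type BDI$(3,q)$, where the first factor is a conic.

**The Cayley Grassmannian.** This is the variety of $3$-planes in $V_7$ closed under the cross product. It has dimension $8$ and index $4$ [M1]. With $\dim A=\dim B=2$ we have
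$$H=(\mathrm{SL}(A)\times \mathrm{SL}(B))/\pm1,\qquad V_7=S^2B\oplus(A\otimes B),\qquad o=S^2B,\qquad \mathfrak p=A\otimes S^3B.$$
The lines through $o$ form an $H$-stable surface in $\mathbb P(\mathfrak p)$, which must be the closed orbit $\mathcal C=\{[a\otimes b^3]\}$. On $V_7$, the element $e=a\otimes b^3$ satisfies $e^2=0$ and $\dim e(S^2B)=1$. So these lines are again the closures of $\exp(\mathbb Ce)\,o$.

**Minimal curves in the family.** Let $\Omega\subset\mathcal X\setminus\mathcal D$ be a small neighbourhood of $x$. Since $x$ is general, every rational curve of degree at most $\delta$ meeting $\Omega$ is free in its fibre. It therefore deforms to nearby fibres and has degree exactly $\delta$.

It follows that the space $\mathcal U$ of one-pointed genus zero stable maps of degree $\delta$ with marked point in $\Omega$ consists of minimal curves, and that the evaluation $\mu:\mathcal U\to\Omega$ is smooth and projective. By (F4), the cotangent line at the marked point is a $\mu$-ample line bundle $\mathcal O(1)$. Put $\mathcal K=\sigma^*\mathcal U$, with central fibre $\mathcal K_0$.

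### 2.4 Degenerations of the space of minimal curves

In the next two lemmas, $(\mathcal K,L)\to\Delta$ is any smooth polarized family that is trivial over $\Delta^*$.

**Lemma 2.2.** *Suppose the general fibre is $(\prod S_i,\mathcal O(1,\dots,1))$, with each $S_i$ as in (F1). Then the family is trivial.*

*Proof.* Let $h_i$ extend the ample generator of $S_i$, and let $\ell_i$ be the class of a line in $S_i$. Limits of lines are irreducible, since they have $L$-degree one.

Let $N\subset\mathcal K_0$ be the limit of a factor $S_i\times\{\mathrm{pt}\}$. Every point of $\mathcal K_0$ is joined to $N$ by a chain of bounded length of limit lines of classes $\ell_j$, $j\neq i$. Any two points of $N$ are joined by such a chain of class $\ell_i$.

On a ruled surface, two horizontal curves are positively proportional modulo the fibre class. Applying this along the chains (cf. [Ko, II.4.19]), every curve $\gamma\subset\mathcal K_0$ satisfies
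$$\gamma\equiv\gamma'+\sum_{j\ne i}c_j\ell_j,$$
where $\gamma'$ is an effective rational cycle on $N$ and $\gamma'\equiv c\,\ell_i$. Thus $h_i\cdot\gamma=c=L\cdot\gamma'\ge0$.

So all $h_i$ are nef, and their sum is ample. Hence $\mathcal K_0$ is Fano, and (F1) and (F2) apply. ∎

**Lemma 2.3.** *Suppose the general fibre is $(\mathbb P^1\times S,\mathcal O(k,1))$, where $S$ is $\mathbb P^1$ or a quadric of dimension at least two. Then there is a vector bundle $\mathcal N$ on $\mathbb P^1\times\Delta$, trivial for $t\ne0$, with the following properties.*

* *In the first case $\mathcal K=\mathbb P(\mathcal N)$. In the second, $\mathcal K\subset\mathbb P(\mathcal N)$ is defined by an everywhere nondegenerate quadratic form.*
* *$L=\mathcal O_{\mathbb P(\mathcal N)}(1)\otimes\mathcal O(k)$, and $H^0(\mathcal N_0(-k))=0$.*

*Proof.* Let $h$ extend $\mathcal O(1,0)$, and consider the limit of the pencil $|h|$ on $\mathcal K_0$. Each member is a limit of copies of $S$, so it is connected by chains of irreducible curves of $h$-degree zero. If there were a base point, each member would contain the support of every other, which is impossible. We get a morphism $f:\mathcal K\to\mathbb P^1\times\Delta$.

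By generic smoothness and Lemma 2.2, $f$ is an $S$-bundle outside finitely many points. Put $\mathcal N=(f_*(L-kh))^*$. This sheaf is reflexive on a smooth surface, hence locally free. In the quadric case the quadratic form extends, and its discriminant has no zeros because it has none in codimension one.

The resulting $S$-bundle agrees with $\mathcal K$ in codimension one, and $L$ is ample on both over $\mathbb P^1\times\Delta$. So they are isomorphic. Finally, a subbundle $\mathcal O(j)\subset\mathcal N_0$ with $j>0$ is isotropic in the quadric case. It gives a curve in $\mathcal K_0$ of $L$-degree $k-j$, so $j<k$. ∎

We return to $\mathcal K=\sigma^*\mathcal U$.

**Proposition 2.4.** *If $X$ is wonderful, then $(\mathcal K,\mathcal O(1))$ is a trivial family. If $X=CG$, then $\mathcal K=\mathbb P(\mathcal N)$ with $\mathcal N_0=\mathcal O(d)\oplus\mathcal O(-d)$ and $0\le d\le2$. In that case $\mathcal O(1)$ embeds $\mathcal K_0$ as the rational normal scroll $S(3-d,3+d)$.*

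This follows from (F1) and the two lemmas, except in type BDI$(3,q)$. That case is proved in Section 7, which is independent of Sections 3–6.

## 3. Restricted type $A$

This case is handled in the spirit of [FL]. Let $L$ be the pullback of $\mathcal O(1)$ from $\mathbb P(J)=\mathbb P^n$. Let $D\subset X$ be the exceptional prime divisor over $Z$, with limit $D_0\subset X_0$. By (F3), a decomposition of $D_0$ into two nonzero effective divisors would extend to $X$. Since $h^0(X,D)=1$, the divisor $D_0$ is reduced and irreducible.

On $X_0$ the bundle $L$ is nef, with $L^n=1$ and $h^0(L)=n+1$. By the basepoint-free theorem and [KO, Theorem 1.1], it defines a birational morphism to $\mathbb P^n$. Thus the lattice $\Lambda=\pi_*L\subset J^*\otimes F$ defines a morphism $\phi:\mathcal X\to\mathbb P(\Lambda^*)$ that is birational on $X_0$.

Minimal curves have intersection number one with $D$. Taking the intersection point and applying $\phi$ gives a morphism $\epsilon:\mathcal K\to\mathbb P(\Lambda^*)$. Its image is the closure of $Z\times\Delta^*$, so $\epsilon(\mathcal K_0)=\phi(D_0)$. We have an inclusion of lattices $\Lambda\subset\Lambda'=H^0(\mathcal K,\epsilon^*\mathcal O(1))$.

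If $\Lambda\ne\Lambda'$, then $\epsilon(\mathcal K_0)$ lies in a hyperplane. Then $L-D_0$ is effective, and so is $L-D$ by (F3). This is false, because $Z$ spans $\mathbb P(J)$. Hence $\Lambda=\Lambda'$.

Since $\mathcal K\cong Z\times\Delta$ and $\operatorname{Aut}Z=G$, we can change the trivialization so that $\Lambda$ is homothetic to $J^*\otimes R$. Now $\mathcal X$ and $X\times\Delta$ both map to $\mathbb P(J)\times\Delta$, birationally on central fibres. Lemma 2.1 gives $X_0\cong X$. ∎

From now on the restricted root system is not of type $A$.

## 4. The canonical connection extends

Let $\nabla$ be the canonical connection of $G/G^\theta$. It is torsion-free, and its geodesics through $o$ are $u\mapsto\exp(uv)\,o$ for $v\in\mathfrak p$. Parallel transport along such a geodesic is given by $\exp(uv)$. The Ricci tensor is $-\frac12\kappa|_{\mathfrak p}$. We regard $\nabla$ as a meromorphic connection along the fibres of $\pi$.

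**Theorem 4.1.** *The connection $\nabla$ is holomorphic near a general point of $X_0$.*

*Proof.* We do not yet know that minimal curves span $T_xX_0$, so we first work on another bundle. By Proposition 2.4,
$$\mathcal E=(\mu_*\mathcal O(1))^*$$
is a vector bundle on $\Omega$, and $\mathcal U\subset\mathbb P(\mathcal E)$ spans each fibre. Let $\hat{\mathcal U}\subset\mathcal E$ be the punctured affine cone. For $e\in\hat{\mathcal U}$, let $\hat T_e$ be the tangent space at $e$ to the fibre of this cone.

The tangent map defines a homomorphism
$$a:\mathcal E\to T_{\mathcal X/\Delta}$$
which kills no vector of $\hat{\mathcal U}$. By the Borel–Weil theorem, $a$ is an isomorphism for $t\ne0$.

Transport $\nabla$ to $\mathcal E$. In a holomorphic frame of $\mathcal E$, write
$$\nabla_{a(v)}w=a(v)(w)+\omega(v)w .$$
The coefficients of $\omega$ can have poles only along $t=0$. Suppose that
$$\omega=t^{-m}\Phi+O(t^{1-m}),\qquad m>0,\quad\Phi\ne0 .$$
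After moving $x$, we may assume that $\Phi:V\to\operatorname{End}V$ is nonzero, where $V=\mathcal E_x$. Steps 1–3 derive a contradiction.

**Step 1. Three identities.** We claim:

1. $\Phi(v)$ is tangent to the cone $\hat{\mathcal U}_x$ for every $v\in V$.
2. $a(\Phi(v)w)=a(\Phi(w)v)$ for all $v,w\in V$.
3. $\Phi(e)\hat T_e=0$ for general $e\in\hat{\mathcal U}_x$.

For $t\ne0$, parallel transport preserves $\hat{\mathcal U}$ and the torsion vanishes. Taking leading coefficients in $t$ gives (1) and (2).

For (3), note that a minimal curve with $t\neq0$ meets $\mathcal D$ at a single point of its normalization. So the preimage of $\mathcal D$ in the universal $\mathbb P^1$-bundle over $\mathcal U$ is supported on a section. Each $e\in\hat{\mathcal U}$ therefore determines a unique parametrization $\gamma_e$ of its minimal curve with
$$\dot\gamma_e(0)=a(e),\qquad \gamma_e(\infty)\in\mathcal D .$$
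It depends holomorphically on $e$, also at $t=0$. For $t\ne0$ it is the geodesic with initial vector $a(e)$. For small $u$ we have $\dot\gamma_e(u)=a(e(u))$, with $e(u)\in\hat{\mathcal U}$ holomorphic in $e$ and $u$.

Next, $(\operatorname{ad}e)^3\mathfrak h=0$ for $[e]\in\mathcal C$. Indeed, in all our cases the nonzero weights of a maximal torus of $H$ on $\mathfrak g$ form a reduced irreducible root system. Take $e$ of highest weight $\lambda$. A weight $\nu$ of $\mathfrak h$ satisfies $|\nu|\le\sqrt3|\lambda|$. Hence $|\nu+3\lambda|>|\lambda|$, and $\nu+3\lambda$ is not a weight of $\mathfrak p$.

Now let $w=[y,e]\in\hat T_e$ with $y\in\mathfrak h$, and let $j(u)$ be the variation of $\exp(ue)\,o$ in the direction $w$. In a parallel frame, $j(u)$ is the $\mathfrak p$-component of $\exp(-u\operatorname{ad}e)y$, which equals $uw$. Thus $j(u)/u$ is parallel and lies in $\hat T_{e(u)}$.

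Take a general $e\in\hat{\mathcal U}_x$ and any $w\in\hat T_e$, and extend them holomorphically along $\sigma$. The corresponding field $j(u,t)/u$ is holomorphic. By (F4) and generic smoothness, $a$ is injective on $\hat T_e$. Hence $j/u=a(s)$ for a holomorphic section $s$ of $\mathcal E$ along the curves, with $s(0,0)=w$. For $t\ne0$ it satisfies
$$\partial_us+\omega(e(u))s=0.$$
The leading coefficient in $t$ gives $\Phi(e)w=0$, which proves (3).

**Step 2. The non-Hermitian cases.** We use the following observation.

> $(*)$ Let $\hat S$ be the cone of highest weight vectors in an irreducible representation, and let $0\ne e\in\hat S$. An infinitesimal linear automorphism of $\hat S$ that kills $\hat T_e$ is zero.

To see this, note that these automorphisms form a reductive Lie algebra. The annihilator of $\hat T_e$ is stable under a Borel subalgebra fixing $[e]$. If it is nonzero, it contains a nonzero scalar or a highest root vector $E_\gamma$ of a simple factor. But a nonzero scalar does not kill $e$, and $E_\gamma E_{-\gamma}e\ne0$.

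If $\mathcal U_x$ is homogeneous and connected, then (1), (3) and $(*)$ give $\Phi(e)=0$ on a spanning set. This is a contradiction.

The remaining non-Hermitian case is $X=CG$ with $d\in\{1,2\}$. Then $V=S^{3+d}B\oplus S^{3-d}B$, and the cone consists of the vectors $e=c\,b^{3+d}+c'b^{3-d}$. Its infinitesimal automorphisms come from $\mathfrak{sl}_2$, the scalars on the two summands, and $\operatorname{Hom}(\mathcal O(-d),\mathcal O(d))$.

Apply $(*)$ to the rational normal curve in the quotient $S^{3+d}B$, and use $b^{3-d}\in\hat T_e$. This shows that $\Phi$ takes values in $\operatorname{Hom}(\mathcal O(-d),\mathcal O(d))$. Hence, for general $e,e'$ in the cone lying over $b,b'$, the vector $\Phi(e')e$ is a nonzero multiple of $b^{3-d}$. By (2), $a(b^{3-d})$ and $a(b'^{\,3-d})$ are proportional. So the tangent map contracts the directrix of the scroll, contradicting (F4).

**Step 3. The Hermitian case.** Here $\mathcal U=\mathcal U_+\sqcup\mathcal U_-$ and $\mathcal E=\mathcal E_+\oplus\mathcal E_-$, and both summands are parallel. By $(*)$, we have $\Phi(V_+)V_+=0$ and $\Phi(V_-)V_-=0$.

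The form $\kappa$ is parallel, and its Gram determinant on $\mathcal E$ is a power of $t$ times a unit. So $\operatorname{tr}\omega$ is holomorphic and $\operatorname{tr}\Phi(v)=0$. After exchanging signs if necessary, there is thus $e\in\hat{\mathcal U}_{+,x}$ such that $\Phi(e)|_{V_-}$ is not a scalar. Choose $e'\in\hat{\mathcal U}_{-,x}$ with
$$\Phi(e)e'\notin\mathbb Ce'.\tag{4}$$
We show that this forces $\mathcal U_{+,x}$ and $\mathcal U_{-,x}$ to meet.

The space $G/H$ is the open orbit in a product $S_+\times S_-$ of compact Hermitian symmetric spaces, and minimal curves correspond to lines in the factors. Let $Y$ be the quotient of $S_+\times S_-$ by $G^\theta/H$. This group is either trivial or exchanges the two factors. Since $Y$ has a unique closed orbit, there is a birational morphism $X\to Y$. Let $L$ be the line bundle on $X$ induced by $\mathcal O(1,1)$. By (F3) and the basepoint-free theorem, it defines a birational contraction $X_0\to Y_0$.

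Minimal curves through $x$ avoid the exceptional locus of this contraction. Indeed, since $Y$ is $\mathbb Q$-factorial, there is an effective exceptional divisor $E$ on $X$ with $L-\varepsilon E$ ample. By (F3), the exceptional locus in $X_0$ lies in the limit of $E$. A general line in a factor avoids any given subset of codimension two, so minimal curves have degree zero on $E$. The assertion follows.

Extend $e$ and $e'$ along $\sigma$. For $t\neq0$, translate the pointed curve $\gamma_{e'}$ by $\exp(ue)$. This defines a meromorphic map $\tau$ from $\mathbb P^1_u\times\Delta$ to the space of pointed stable maps to fibres of $\pi$. For fixed $t\ne0$, these curves sweep out the product of a line in $S_+$ and a line in $S_-$. On this surface $L^2=2$.

The tangent direction of $\tau(u,t)$ is parallel along $\gamma_e$. If $\tau$ were holomorphic at $(0,0)$, the leading coefficient of the parallel transport equation would contradict (4). So a resolution of $\tau$ has an exceptional curve that maps onto a curve in $\mathcal U_{-,x}$. The corresponding minimal curves sweep out a surface through $x$, on which $L^2\ge1$. Since $L$ is nef and the total degree is $2$, the ruled surface defined by $\tau|_{t=0}$ has $L^2\le1$.

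Resolve that surface and contract the $L$-trivial curves in its fibres. We obtain a Hirzebruch surface mapping to $Y_0$, on which $L$ is nef, has fibre degree one, and has square at most one. The map to $Y_0$ therefore factors through the map given by $|L|$, whose image is $\mathbb P^1$ or $\mathbb P^2$.

The marked section and the fibre over $u=0$ become lines through a common point $z$ lying over $x$. The first represents a point of $\mathcal U_{+,x}$ and the second a point of $\mathcal U_{-,x}$. Both avoid the preimage of the locus where $Y_0\dashrightarrow X_0$ is undefined. The lines through $z$ with this property form a connected family, which maps to $\mathcal U_x$. This contradicts $\mathcal U_x=\mathcal U_{+,x}\sqcup\mathcal U_{-,x}$.

**Step 4. Minimal curves span the tangent space.** We have shown that $\omega$ is holomorphic. Since $\nabla$ is torsion-free,
$$[a(v),a(w)]=a(\nabla_{a(v)}w-\nabla_{a(w)}v).$$
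Hence the distribution on $X_0$ spanned by the tangents of minimal curves is integrable.

Suppose it is not the whole tangent sheaf. On the open set where it is a subbundle, chains of minimal curves stay in leaves. So the rational quotient by these chains [Ko, IV.4.17] has positive dimension. We get a pencil $|M|$ without fixed divisor whose rational map is constant on general minimal curves. General free curves avoid its base locus, so $M$ has degree zero on minimal curves.

By (F3), the pencil extends to $X$. It gives a nonconstant rational function on $X$ that is constant along general minimal curves. This is impossible, since $\mathcal C$ spans $\mathfrak p$.

Thus $a$ is an isomorphism at a general point of $X_0$, and $\nabla$ is holomorphic there. ∎

**Corollary 4.2.**

1. *We have $\kappa(\mathcal T,\mathcal T)\subset R$.*
2. *The map $v\mapsto\exp(v)\,o$ extends to a biholomorphism from a neighbourhood of the origin in the total space of $\mathcal T$ to a neighbourhood of $x$ in $\mathcal X$.*
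3. *Every element of $\Gamma(F)$ that preserves $\mathcal T$ extends to an automorphism of $\mathcal X$.*
4. *If $\mathcal T=\mathfrak p\otimes R$, then $X_0\cong X$.*

*Proof.* The Ricci tensor and the exponential map of $\nabla$ are holomorphic. This gives (1) and (2). Parts (3) and (4) follow from (2) and Lemma 2.1. ∎

## 5. Proof of Theorem A

By Proposition 2.4 and the equality $\mathcal T=\sigma^*\mathcal E$, we have $\mathcal T=g(\mathfrak p\otimes R)$ for some $g\in\operatorname{Aut}^0(\hat{\mathcal C})(F)$.

**Claim.** After changing the trivialization, there is a $\kappa$-orthogonal grading $\mathfrak p=\bigoplus_c\mathfrak p_c$ such that
$$\mathcal T=\bigoplus_c t^c\,\mathfrak p_c\otimes R .$$
If $\mathfrak p\ne\mathfrak p_0$, there are also a graded Cartan subspace $\mathfrak a\not\subset\mathfrak p_0$ and a finite group $M\subset\Gamma$ preserving the grading, with these two properties:

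* $\mathfrak p^M=\mathfrak a$.
* Every linear map of $\mathfrak a$ that acts by a sign on each graded piece is induced by an element of $\Gamma$.

By Corollary 4.2(1), all exponents in such a grading are nonnegative. We prove the claim in three cases.

*(a) Neither Hermitian nor CII.* The group $\operatorname{Aut}^0(\hat{\mathcal C})$ is generated by $H$ and the scalars, so we can arrange that $\mathcal T=t^c\mathfrak p\otimes R$. Take any Cartan subspace $\mathfrak a$, and let $M$ be the $2$-torsion of the torus $\exp\mathfrak a\subset G$. The character lattice of this torus is the restricted root lattice. The restricted root system is reduced in these cases, so no root is divisible by two in that lattice. Hence $\mathfrak p^M=\mathfrak a$. The map $-1$ is induced by $\theta$.

*(b) Type CII.* Here $\mathfrak p=V'\otimes V''$ with $V',V''$ symplectic, and $\mathcal T$ is a tensor product of two lattices. By the normal form for skew forms over $R$, we can take these lattices to be $\bigoplus t^{a_i}V'_i\otimes R$ and $\bigoplus t^{b_j}V''_j\otimes R$, for orthogonal decompositions into symplectic planes.

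If some exponent $a_i+b_j$ is positive, renumber so that $a_1+b_1>0$. Identify $V'_i$ with $V''_i$ for $i\le p$. Let $M$ be the image of a product of $q$ quaternion groups, where the $i$-th acts on $V''_i$ and, for $i\le p$, also on $V_i'$. Its fixed space is the standard Cartan subspace, with one line in each $V'_i\otimes V''_i$. The restricted Weyl group contains all sign changes of these lines.

*(c) Hermitian type.* The group $H$ surjects onto each $\operatorname{Aut}^0(\hat{\mathcal C}_\pm)$. So $\mathcal T=g_+(\mathfrak p_+\otimes R)\oplus g_-(\mathfrak p_-\otimes R)$ with $g_\pm\in H(F)$. By the Cartan decomposition of $g_+^{-1}g_-$, we can arrange that
$$\mathcal T=\bigoplus_\gamma t^{\langle\lambda,\gamma\rangle}(\mathfrak g_\gamma\oplus\mathfrak g_{-\gamma})\otimes R .$$
Here $\lambda$ is a cocharacter of a maximal torus of $H$, and $\gamma$ runs over the roots of $\mathfrak p_+$.

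The largest exponent is attained at an extreme weight $\gamma_1$ of $\mathfrak p_+$. Extend it to a Harish-Chandra system $\gamma_1,\dots,\gamma_r$ of strongly orthogonal long roots. Let $M$ be generated by the Chevalley involution $E_\gamma\mapsto-E_{-\gamma}$ and the $N$-torsion of $\bigcap\ker\gamma_i$, for $N$ sufficiently divisible. The only roots in $\sum\mathbb Z\gamma_i$ are the $\pm\gamma_i$. So $\mathfrak p^M$ is the Cartan subspace spanned by the vectors $E_{\gamma_i}-E_{-\gamma_i}$. The restricted Weyl group again contains all sign changes. This proves the claim.

**End of the proof.** If $\mathfrak p=\mathfrak p_0$, we are done by Corollary 4.2(4). Suppose not.

The group $M$ acts on $\mathcal X$. Let $\mathcal Y$ be the component of $\mathcal X^M$ containing $\sigma$. It is smooth and projective over $\Delta$, with connected fibres. Its general fibre is $Y=\overline{\exp(\mathfrak a)\,o}$, the toric variety of the fan of restricted Weyl chambers [DP].

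Corollary 4.2(2) gives coordinates $(v,t)\mapsto(\exp(\sum t^cv_c)\,o,\,t)$ near $x$. In them, the vector field $t\partial_t$ of $X\times\Delta^*$ becomes
$$t\partial_t-\sum_c c\,v_c\,\partial_{v_c}.$$
It therefore has no pole along $X_0$, and it restricts to a holomorphic vector field on $\mathcal Y_0$.

Let $c_0>0$ be the greatest common divisor of the exponents occurring in $\mathfrak a$. Near $x$, the flow at time $\pi i/c_0$ is the linear map $w$ that acts by $(-1)^{c/c_0}$ on $\mathfrak a\cap\mathfrak p_c$. Note that $w\ne1$.

By the claim, $w$ also acts on $Y$ and preserves $-K_X|_Y$. By Lemma 2.1 it extends to $\mathcal Y$. On $\mathcal Y_0$ it equals the flow of a vector field, so it acts trivially on cohomology. Hence it acts trivially on $H^2(Y,\mathbb Z)=\operatorname{Pic}Y$.

Choose a ray $\rho$ of the fan with $w\rho\ne\rho$. The toric divisors of $\rho$ and $w\rho$ are linearly equivalent, so some character is positive on exactly one ray. But a nonzero character is dominant for some chamber. As the restricted root system is irreducible, the character is positive on all $r\ge2$ rays of that chamber. This contradiction proves Theorem A. ∎

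## 6. Proof of Theorem B

Let $X=CG$, with $\mathcal N$ and $d$ as in Proposition 2.4.

**Step 1. An involution preserving $\mathcal T$.** We claim that $\mathcal T$ is preserved by a map $w=w_A\otimes S^3w_B$ defined over $F$, where $w_A$ and $w_B$ both have eigenvalues $1,-1$. This is clear if $d=0$.

Let $d>0$. Since $H^1(\mathcal N_0(d))=0$, the summand $\mathcal O(-d)$ of $\mathcal N_0$ lifts. We get an extension
$$0\to\mathcal O(-d)\to\mathcal N\to\mathcal O(d)\to0$$
with class $\eta\in H^0(\mathcal O(2d-2))^*\otimes R$. Choose an $R$-basis $y,z$ of $H^0(\mathcal O(1))\otimes R$. If $d=2$, diagonalize $\eta$, so that $\eta(yz)=0$.

The involution $(y,z)\mapsto(y,-z)$ preserves the extension class up to sign. So it lifts to $\mathcal N$ and acts on $\mathcal T$. Over $F$, the space $A=H^0(\mathcal N)$ is $\langle y,z\rangle$ if $d=1$, and is $\ker\eta\subset\langle y^2,yz,z^2\rangle$ if $d=2$. In both cases the two eigenvalues on $A$ are opposite. This proves the claim.

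The map $w$ is the action of the involution $(iw_A,iw_B)\in H(F)$. After conjugating, we may assume that it is constant. By Corollary 4.2(3), $w$ and $\theta$ act on $\mathcal X$. The involution $\theta w$ has the same form as $w$, and there is an orthogonal decomposition
$$\mathcal T=\mathcal T^w\oplus\mathcal T^{\theta w}$$
into lattices of rank four.

**Step 2. The fixed locus of $w$.** Let $\mathcal M$ be the component of $\mathcal X^w$ containing $\sigma$. It is a smooth family of fourfolds. We identify its general fibre $M$.

The eigenspaces $V^+$ and $V^-$ of $w$ on $V_7$ have dimensions $3$ and $4$. Like $o$, every point of $M$ has the form $l\oplus P$, with $l\subset V^+$ a line and $P\subset V^-$ a plane. Closure under the cross product gives $P\times P\subset l$.

The cross product $\bigwedge^2V^-\to V^+$ is the projection onto the self-dual part. So the condition $P\times P\subset l$ defines the blow-up of $Q^4=\mathrm{Gr}(2,V^-)$ along a smooth plane section. By dimension, $M$ is this blow-up. Let $h$ be the hyperplane class of $Q^4$ and $E$ the exceptional divisor. The Plücker class restricts to $L=2h-E$, and
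$$-K_M=2L,\qquad L^4=22,\qquad b_2(M)=2 .$$

Since $L$ is ample on $\mathcal M_0$, this fibre is a Fano fourfold of index two with the same invariants. In the classification of such fourfolds ([W2]; see also [IP, §12.7]), the only one with these invariants is the blow-up of a smooth $Q^4$ along a conic whose plane is not contained in $Q^4$. All these conics are equivalent. Thus $\mathcal M_0\cong M$, and $\mathcal M\cong M\times\Delta$.

**Step 3. The form $\kappa$ is unimodular on $\mathcal T$.** The group $\operatorname{Aut}^0M=\mathrm{SO}_3\times\mathrm{SO}_3$ is the image of $G^w\cong\mathrm{SO}_4$. By Step 2, the relative vector fields on $\mathcal M$ form a lattice
$$\Lambda=\operatorname{Ad}(g)(\mathfrak g^w\otimes R),\qquad g\in G^w(F).$$
The form $\kappa$ is unimodular on $\Lambda$. Since $\theta$ acts on $\mathcal M$, it preserves $\Lambda$. So the $(-1)$-eigenlattice $\Lambda^-$ is a unimodular lattice in $\mathfrak p^w\otimes F$.

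Evaluation along $\sigma$ gives $\Lambda^-\subset\mathcal T^w$. As $\kappa$ is integral on $\mathcal T^w$, equality holds. The same argument applies to $\theta w$. Hence $\kappa$ is nondegenerate on $\mathcal T/t\mathcal T$.

**Step 4. Conclusion.** Up to a constant,
$$\kappa(a\otimes b^3,a'\otimes b'^3)=\langle a,a'\rangle\langle b,b'\rangle^3.$$
So the pairing between the rulings of $\mathcal K$ over $b$ and $b'$ vanishes to order three along $b=b'$. This persists at $t=0$.

Suppose $d>0$. For any $e'$ in the cone over $\mathcal K_0$, the binary form $b\mapsto\kappa(b^{3-d},e')$ has degree less than three and has a triple zero. It is therefore zero. So the directrix lies in the kernel of $\kappa$, contradicting Step 3.

Hence $d=0$. As in Section 5(a), we can arrange that $\mathcal T=t^c\mathfrak p\otimes R$. Step 3 gives $c=0$, and Corollary 4.2(4) gives $X_0\cong CG$. ∎

## 7. Proposition 2.4 in type BDI$(3,q)$

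Here $q\ge4$, $\mathfrak p=\mathbb C^3\otimes\mathbb C^q$ and
$$\mathcal C=Q^1\times Q^{q-2}\subset\mathbb P^2\times\mathbb P^{q-1}.$$
By Lemma 2.3, $\mathcal K$ is the quadric bundle of a self-dual bundle $\mathcal N$ with $H^0(\mathcal N_0(-2))=0$. We must show that $\mathcal N_0$ is trivial. We do this by extending $\mathcal N$ from the conic $Q^1$ to the plane.

**Step 1. A degeneration of the Segre variety.** There is a birational morphism $X\to\mathrm{Gr}(3,q+3)$. It is an isomorphism over the planes on which the quadratic form has corank at most one. Let $L$ be the pullback of $\mathcal O(1)$. By (F3), it defines a birational contraction $X_0\to Y_0$, which is an isomorphism near $x$.

The lines of the Grassmannian through $o$ are parametrized by $\mathbb P^2\times\mathbb P^{q-1}$. Those in $\mathcal C$ give the minimal curves. The others avoid the locus of corank at least two, and so lift to curves of a single class $\ell$ on $X$. Let $\overline{\mathcal M}$ be the normalized closure of these lifts, for $t\ne0$, in the space of stable maps with marked point on $\sigma$.

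In each such stable map, the marked point lies on the unique component of positive $L$-degree. This component is free because $x$ is general. Deforming it to a nearby fibre shows that it is either minimal or of class $\ell$. In the second case it is the whole curve.

By (F4), applied to curves of degree one on $Y_0$, the tangent direction defines a morphism $\overline{\mathcal M}\to\mathbb P(\mathcal T)$, and only finitely many marked components have a given direction. Let $\overline{\mathcal M}\to\mathcal S\to\mathbb P(\mathcal T)$ be the Stein factorization. The marked component is constant on the fibres of $\overline{\mathcal M}\to\mathcal S$. The space $\mathcal S$ is normal, has general fibre $\mathbb P^2\times\mathbb P^{q-1}$, and has the following properties.

* The natural map $\mathcal K\to\mathcal S$ is injective.
* Let $\Sigma\subset\mathcal S_0$ be the preimage of the VMRT at $x$. Then $\mathcal S^\circ=\mathcal S\setminus\Sigma$ is smooth over $\Delta$, since the points of $\mathcal S_0\setminus\Sigma$ are irreducible free curves.
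* By (F4), the VMRT is irreducible of dimension $q-1$ and of degree $\deg\mathcal C>1$. So it contains no linear $\mathbb P^{q-1}$.

The fibre $\mathcal S_0$ is connected in codimension one by Grothendieck's connectedness theorem, and it is smooth outside codimension two. Hence it is irreducible.

**Step 2. A degeneration of the plane.** Let $\mathcal P$ be the normalized closure of $\mathbb P^2\times\Delta^*$ in $\mathrm{Gr}(q,\mathcal T)$, with tautological bundle $\mathcal V$. We have a projection $p$ and a birational morphism $f$:
$$\mathcal P\xleftarrow{\ p\ }\mathbb P(\mathcal V)\xrightarrow{\ f\ }\mathcal S .$$
By Step 1, $f^{-1}(\mathcal S^\circ)\to\mathcal P$ is smooth and surjective.

The tangent map gives a homomorphism $\mathcal N(-2)\to\mathcal T\otimes\mathcal O$, and this is injective on every fibre. Otherwise, a general line through a point of the projectivized kernel would meet the quadric in two points. That line, with the kernel removed, would be contracted in $\mathbb P(\mathcal T)$ and hence in $\mathcal S$. This contradicts the injectivity of $\mathcal K\to\mathcal S$.

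We obtain $\iota:\mathbb P^1\times\Delta\to\mathcal P$ with $\iota^*\mathcal V=\mathcal N(-2)$. Let $\mathcal Q$ be its image, and put $\mathcal W=f(p^{-1}\mathcal Q)$. The fibre $\mathcal Q_0$ is an irreducible curve. The fibre $\mathcal W_0$ is irreducible of dimension $q$ and contains $\mathcal K_0$.

There is exactly one component $P$ of $\mathcal P_0$ for which $p^{-1}P$ dominates $\mathcal S_0$. Let $E$ be any other component. The image of $p^{-1}E$ in $\mathbb P(\mathcal T)$ is a $q$-fold containing a two-parameter family of linear spaces $\mathbb P^{q-1}$, so it is a linear $\mathbb P^q$. The fibres of $p^{-1}E\to\mathbb P^q$ are ample divisors on $E$, or all of $E$, and hence are connected. So $f(p^{-1}E)\to\mathbb P^q$ is bijective.

As $q\ge4$, the space $\mathbb P^q$ does not contain two disjoint subvarieties of dimension $q-2$, whereas $\mathcal K_0$ does. Thus $f(p^{-1}E)\ne\mathcal W_0$. It follows that $\mathcal Q_0\not\subset E$, and that $f^*\mathcal W=p^{-1}\mathcal Q$ over $\mathcal S^\circ$. By smooth descent, $\mathcal Q$ is Cartier. Since $\mathcal Q\cap E$ is finite, it is empty.

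Extend $\mathcal O(1,0)$ to the smooth space $\mathcal S^\circ$. Its pullback descends in the same way to a line bundle $h$ on $\mathcal P$. Since $\mathcal S_0$ is irreducible, $2h\sim\mathcal Q$. Therefore $h$ is nef, it is numerically trivial on every $E$, and $h^2\cdot P=1$.

A section of $h$ that vanishes on $P$ vanishes on $\mathcal S_0\setminus\Sigma$, so it is divisible by $t$. Hence $H^0(\mathcal P,h)$ gives three independent sections on $P$. As $h|_P$ is nef of square one, the Hodge index theorem shows that they have no common zero on $P$. They have none on the other components either, by connectedness and numerical triviality.

We get a birational morphism $\mathcal P\to\mathbb P^2\times\Delta$. It is an isomorphism over the complement of finitely many points. It is also an isomorphism near $\mathcal Q$, since no $h$-trivial curve meets $\mathcal Q$.

**Step 3. Triviality.** Extend $\mathcal V\otimes h$ to a reflexive sheaf $\mathcal G$ on $\mathbb P^2\times\Delta$. It is trivial for $t\ne0$, and $\mathcal G_0$ is torsion-free. Put $\mathcal G'=\mathcal G_0^{**}$. Under the map $\mathbb P^1\to\mathbb P^2$ of degree two induced by $\iota$, the bundle $\mathcal G'$ pulls back to $\mathcal N_0$.

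Suppose $\mathcal G'(-j)$ has a nonzero section for some $j\ge1$. Divide it by the largest possible power of the equation of the image curve. We get a nonzero section of $\mathcal N_0(-2j')$ with $j'\ge1$, which does not exist. The same argument applies to $\mathcal G'^*$, because $\mathcal N_0$ is self-dual. By Serre duality,
$$H^0(\mathcal G'(-j))=H^2(\mathcal G'(-j))=0\qquad(j=1,2).$$
On the other hand, $\chi(\mathcal G'(-j))\ge\chi(\mathcal G_0(-j))=0$. So $\mathcal G'(-1)$ and $\mathcal G'(-2)$ have no cohomology, and $\mathcal G'$ is trivial by Beilinson's theorem. Hence $\mathcal N_0$ is trivial.

This completes the proof of Proposition 2.4, and with it the proof of Theorem A. ∎
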